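\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Preper}{Preper}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Preperiodic points in every dimension]{Counting and recognising preperiodic points in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Northcott proved that an endomorphism $f$ of $\PP^N$ of degree at least $2$ has finitely many preperiodic points over any number field. We prove a bound that is polynomial in the degree $n$ of the field and in the logarithmic height of $f$. For fixed $f$ it is $O((n\log n)^N)$, which is optimal apart from the logarithm. This extends theorems of Baker (for $\PP^1$) and Masser (for abelian varieties) to all polarised dynamical systems. We deduce that, in any fixed dimension, preperiodicity and the orbit problem are decidable in deterministic polynomial time, with the number field part of the input. We also show that almost all periodic points have degree exponential in their period.
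\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of $\PP^N$, given by forms of degree $d\ge2$ over a number field $K$ of degree $n$. We ask how quickly one can decide whether a point $P\in\PP^N(K)$ is preperiodic, that is, whether its canonical height is zero. By Northcott's theorem \cite{No} it is enough to iterate $f$ until a point repeats or the height becomes large. The difficulty is to know how long this can take. Counting all points of bounded height gives an estimate that is exponential both in $n$ and in the logarithmic height $h(f)$. Reduction modulo a good prime bounds the period \cite{MS,Hu1} and underlies the algorithm of Hutz \cite{Hu2}, but that bound involves the size of a residue field, which may be exponential in $n$.

Much better estimates are known in two cases. For a fixed map of $\PP^1$, Baker \cite{Ba} showed that only $O(n\log n)$ points over $K$ have canonical height below a small multiple of $1/n$. Bounds in terms of the number of bad places are due to Benedetto \cite{Be} for polynomials and to Yap \cite{Y2} for rational maps. For an abelian variety of dimension $g$, Masser \cite{Ma} obtained $O((n\log n)^g)$ by transcendence methods; see \cite{GR} for an explicit version. For general maps in higher dimension, Looper \cite{Lo} extended Baker's inequality for Green functions, and Yap \cite{Y1} proved a quantitative equidistribution theorem with applications to surfaces. We know of no earlier polynomial bound for the number of preperiodic points of an arbitrary endomorphism of $\PP^N$.

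We prove such a bound. With $h^+=\max(1,h(f))$, it reads
\begin{equation}\label{eq:intro}
 \#\Preper(f,K)\le C(N,d)\,\bigl(nh^+\log(2nh^+)\bigr)^N .
\end{equation}
Theorem~\ref{thm:count} is an explicit and more general statement. It also covers subvarieties, points of bounded canonical height, and all extensions of $K$ of bounded degree at once. The proof uses no Green functions. Its main new step is to apply a singular value estimate from numerical linear algebra to the matrix that passes between two sets of interpolation points.

The first application is to the question we began with. We fix $N$ and make the following conventions about the input:
\begin{enumerate}
\item[(a)] $K=\QQ(\theta)$ is given by the minimal polynomial of an algebraic integer $\theta$;
\item[(b)] $f$ is given by forms with coefficients in $\ZZ[\theta]$, and points by coordinates in $\ZZ[\theta]$;
\item[(c)] polynomials are written densely, and integers in binary.
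\end{enumerate}
We show that one can then decide in polynomial time whether $P$ is preperiodic, and whether a second point lies in its orbit. The latter is the analogue of the theorem of Kannan and Lipton \cite{KL} for linear maps. The second application is that almost all solutions of $f^j(P)=P$ have degree greater than $d^{j/2}/j$.

The conjecture of Morton and Silverman \cite{MS} asks for a bound as in \eqref{eq:intro} with no dependence on $h(f)$, and we do not prove this. Also, our algorithm tests a given point; it does not list all preperiodic points.

\section{A Polynomial Form of Northcott's Theorem}\label{sec:statement}

We use the following notation throughout:
\begin{itemize}
\item $K$ is a number field of degree $n$, with a fixed embedding $\Kb\subset\CC$;
\item $S=K[x_0,\ldots,x_N]$ with $N\ge1$, and $S_j$ is its part of degree $j$;
\item $F=(F_0,\ldots,F_N)\in S_d^{N+1}$, with $d\ge2$, has no zero in $\PP^N(\Kb)$, and $f$ is the endomorphism it defines;
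\item $h$ is the absolute logarithmic height on any projective space, formed with the Euclidean norm at Archimedean places and the maximum norm at the others;
\item $h_\infty$ is the height formed with the maximum norm at all places, and $h(f)$ is $h_\infty$ of the vector of coefficients of $F$;
\item $\hh(P)=\lim_i d^{-i}h(f^i(P))$ is the canonical height of Call and Silverman \cite{CS};
\item $c\ge1$ is a real number with $\abs{h-\hh}\le c$ on $\PP^N(\Kb)$.
\end{itemize}
Recall that $h\ge0$, that $\hh\circ f=d\hh$, that $\hh$ is invariant under $\Gal(\Kb/K)$, and that $\hh$ vanishes exactly at the preperiodic points. An explicit value for $c$ is given in Lemma~\ref{lem:c}.

For an integer $D\ge1$ and a real number $B\ge0$, put
\[
 Z(D,B)=\{P\in\PP^N(\Kb): [K(P):K]\le D,\ \hh(P)\le B\}.
\]
This set is Galois stable, and it is finite by Northcott's theorem.

\begin{thm}\label{thm:count}
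Let $A=50\,Nd\,nD^2c$. For every integral closed subscheme $W\subset\PP^N_K$ of dimension $k$,
\[
 \#\bigl(Z(D,B)\cap W(\Kb)\bigr)\le
 \deg(W)\Bigl(1200\,Nd\,A\log A\cdot e^{64NnD^2B}\Bigr)^k .
\]
\end{thm}

Taking $W=\PP^N$, $D=1$ and $B=0$, and applying Lemma~\ref{lem:c}, gives \eqref{eq:intro}.

\begin{thm}\label{thm:alg}
Fix $N$. There is a deterministic algorithm which, given $K$, $f$ and $P,Q\in\PP^N(K)$, does the following in time polynomial in the length of the input.
\begin{enumerate}
\item It decides whether $P$ is preperiodic, and if so lists its orbit.
\item It decides whether $f^i(P)=Q$ for some $i\ge0$, and if so finds the least such $i$.
\end{enumerate}
\end{thm}

The proof of Theorem~\ref{thm:count} has five steps:
\begin{enumerate}
\item Embed $\PP^N$ by forms of large degree $M$, so that preperiodic points have height only $O(\log M)$ (Section~\ref{sec:1}).
\item Deduce that independent small points span a parallelepiped whose volume is not too small (Section~\ref{sec:2}).
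\item Inside any large set of points, find two large subsets separated by an annulus (Section~\ref{sec:3}).
\item Show that two separated bases cannot both have large volume (Section~\ref{sec:4}).
\item Compare the two estimates, by induction on $\dim W$ (Section~\ref{sec:5}).
\end{enumerate}
Theorem~\ref{thm:alg} is deduced in Section~\ref{sec:alg}, and the last section contains examples.

\section{Step 1: Choosing an Embedding $\Phi$}\label{sec:1}

Spanning sets made from the iterates of $F$ were used by Baker \cite{Ba} for $N=1$ and by Looper \cite{Lo} in general. We need a version that is a tensor product. Put $a=N(d-1)$.

\begin{lemma}\label{lem:mac}
For every $j\ge a$ we have $S_{j+d}=S_jF_0+\cdots+S_jF_N$.
\end{lemma}
\begin{proof}
The $F_i$ have no common zero, so they form a regular sequence. The Hilbert series of $S/(F_0,\ldots,F_N)$ is therefore $(1+t+\cdots+t^{d-1})^{N+1}$, a polynomial of degree $a+d-1$.
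\end{proof}

Let $L\ge1$ be an integer, to be chosen in Section~\ref{sec:5}, and set
\[
 q=d^L,\qquad M=a(1+d+\cdots+d^{L-1})=N(q-1).
\]
Writing $F^i$ for the $i$-th iterate of $F$, define
\[
 \Phi(x)=x^{\otimes a}\otimes F(x)^{\otimes a}\otimes\cdots\otimes F^{L-1}(x)^{\otimes a}.
\]
The coordinates of $\Phi$ lie in $S_M$, and $\Phi(x)\ne0$ for $x\ne0$.

\begin{prop}\label{prop:phi}
The coordinates of $\Phi$ span $S_M$. For every $P\in\PP^N(\Kb)$,
\[
 h(\Phi(P))\le Nq\,\hh(P)+NdLc .
\]
\end{prop}
\begin{proof}
Applying Lemma~\ref{lem:mac} $b$ times shows that $S_{a+db}$ is spanned by the products $g\cdot(g'\circ F)$ with $g\in S_a$ and $g'\in S_b$. Since
\[
 N(d^L-1)=a+d\cdot N(d^{L-1}-1),
\]
the first claim follows by induction on $L$. The norms defining $h$ are multiplicative on tensor products of vectors, so
\[
 h(\Phi(P))=a\sum_{i<L}h(f^i(P))\le a\sum_{i<L}\bigl(d^i\hh(P)+c\bigr)=M\hh(P)+aLc. \qedhere
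\]
\end{proof}

Lemma~\ref{lem:mac} also gives the standard estimate for $c$.

\begin{lemma}\label{lem:c}
Let $u=\binom{(N+1)d}{N}$. One may take $c=u\,(h(f)+2\log u)$.
\end{lemma}
\begin{proof}
We have $u=\dim S_{a+d}$. The map $S_a^{N+1}\to S_{a+d}$ given by $(g_i)\mapsto\sum g_iF_i$ is onto, and each entry of its matrix is zero or a coefficient of $F$. Let $\Theta$ be a non-zero $u\times u$ minor. By Cramer's rule, $\Theta x_j^{a+d}=\sum_ig_{ji}F_i$. For each $j$ the forms $g_{ji}$ have at most $u$ non-zero coefficients in all, and each of these is a minor of size $u-1$ up to sign. In maximum norms at a place $v$ we obtain
\[
 \abs{\Theta}_v\,\abs{x}_v^{d}\le\epsilon_v\,\abs{F}_v^{u-1}\,\abs{F(x)}_v,
\]
where $\epsilon_v=u!$ if $v$ is Archimedean and $\epsilon_v=1$ otherwise. The product formula gives
\[
 d\,h_\infty(P)\le h_\infty(f(P))+(u-1)h(f)+\log u!.
\]
The triangle inequality gives $h_\infty(f(P))\le d\,h_\infty(P)+h(f)+\log u$. Summing the telescoping series for $\hh$, we find $\abs{\hh-h_\infty}\le u(h(f)+\log u)$. Finally, $0\le h-h_\infty\le\frac12\log(N+1)\le u\log u$.
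\end{proof}

\section{Step 2: Bounding Volumes from Below}\label{sec:2}

In this section and in Section~\ref{sec:4}, $W\subset\PP^N_K$ is an integral closed subscheme of dimension at least $1$, with ideal $I$. Put
\[
 H(j)=\dim_K(S/I)_j,\qquad m=H(M),\qquad V=(S/I)_M\otimes_K\CC .
\]
A \emph{frame} is a set $\Sigma$ of $m$ points of $W(\Kb)$ on which no non-zero element of $V$ vanishes. Equivalently, the matrix of values on $\Sigma$ of a $K$-basis of $(S/I)_M$ is invertible. In particular, every Galois conjugate of a frame is a frame.

Choose a coordinate vector $x_P$ for each point $P$ of a frame $\Sigma$. By Proposition~\ref{prop:phi} the vectors $\Phi(x_P)$ are linearly independent. Using Euclidean norms, we define
\[
 \vol(\Sigma)=\frac{\norm{\bigwedge_{P\in\Sigma}\Phi(x_P)}}{\prod_{P\in\Sigma}\norm{\Phi(x_P)}} .
\]
This does not depend on the choice of the $x_P$, and it lies in $(0,1]$ by Hadamard's inequality.

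\begin{prop}\label{prop:lower}
Let $\Sigma$ be a frame whose points satisfy $\hh\le B$ and are defined over a finite Galois extension $K'/K$ with group $G$. Then
\[
 \frac1{\#G}\sum_{\gamma\in G}-\log\vol(\gamma\Sigma)\le m\,nN\,(qB+dLc).
\]
\end{prop}
\begin{proof}
Take the $x_P$ over $K'$, and put $\omega=\bigwedge_P\Phi(x_P)\ne0$. The quantity
\[
 [K':\QQ]\Bigl(\sum_{P\in\Sigma}h(\Phi(P))-h(\omega)\Bigr)
\]
is a sum of local terms, one for each embedding $K'\to\CC$ and one for each finite place. Every term is non-negative, by Hadamard's inequality or by the ultrametric inequality. The embeddings that fix $K$ are the elements $\gamma\in G$, and the term of $\gamma$ is $-\log\vol(\gamma\Sigma)$, because $\Phi$ is defined over $K$. Now discard the other terms, and use $h(\omega)\ge0$, the equality $[K':\QQ]=n\,\#G$, and Proposition~\ref{prop:phi}.
\end{proof}

\section{Step 3: Finding Two Separated Sets}\label{sec:3}

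If a Galois orbit of size at most $D$ meets a disc, then a proportion at least $1/D$ of the orbit lies in the disc, however small the disc is. This observation is familiar from applications of quantitative equidistribution (compare \cite{FR,Y1}). We choose the radius from the points themselves, so that no constant depends on $f$.

\begin{lemma}\label{lem:sep}
Let a group act on a finite set $T$ with orbits of size at most $D$, and let $\varphi\colon T\to\CC$ be injective. Let $0<r<1$ and $\delta=r^2/50$, and suppose that $\delta\,\#T>D$. Then there are stable subsets $T_1,T_2\subset T$, each with at least $\delta\,\#T$ elements, and a function $\psi=\alpha\varphi+\beta$ with $\alpha,\beta\in\CC$, such that
\begin{enumerate}
\item every orbit in $T_1$ contains a point where $\abs{\psi}\le r$;
\item $\abs{\psi}\ge1$ at every point of $T_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a closed disc $\Omega\subset\CC$, let $T(\Omega)$ be the union of the orbits that meet $\varphi^{-1}(\Omega)$. Among the discs with $\#T(\Omega)\ge\delta\,\#T$ there is one of least radius, since each of the finitely many non-empty subsets of $\varphi(T)$ has a smallest enclosing disc. Call it $\Omega_1$, with centre $w$ and radius $\rho$. A disc of radius zero has $\#T(\Omega)\le D$, so $\rho>0$.

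Let $\Omega_2$ be the closed disc with centre $w$ and radius $\rho/r$. Take a maximal subset of $\Omega_2$ whose points are at mutual distance greater than $\rho/2$. Comparing areas shows that it has at most $(4/r+1)^2\le25/r^2$ elements. The closed discs of radius $\rho/2$ about these points cover $\Omega_2$. By the minimality of $\rho$,
\[
 \#T(\Omega_2)<\frac{25}{r^2}\,\delta\,\#T=\frac{\#T}{2}.
\]
Take $T_1=T(\Omega_1)$, $T_2=T\setminus T(\Omega_2)$ and $\psi=r(\varphi-w)/\rho$.
\end{proof}

\section{Step 4: Bounding Volumes from Above}\label{sec:4}

We keep the notation of Section~\ref{sec:2}, and put $\nu=\lfloor m/q\rfloor$. We need two lemmas, one on Hilbert functions and one on matrices.

\begin{lemma}\label{lem:hilb}
We have $\nu\ge1$ and $H(M)-H(M-1)\le\nu$.
\end{lemma}
\begin{proof}
Since $\dim W\ge1$, two of the $x_i$ are algebraically independent in $S/I$. Hence $m\ge M+1\ge q$.

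The monomials outside an initial ideal of $I$ form a basis of $S/I$, and this set of monomials is closed under taking divisors. Consider the pairs $(x^e,i)$, where $x^e$ is such a monomial of degree $M$ and $e_i>0$. Give the pair weight $e_i$, so that the total weight is $MH(M)$. The pair is determined by $i$ and $x^{e'}=x^e/x_i$, and its weight is $e_i'+1$. Since $\sum_i(e'_i+1)=M+N$, we get
\[
 MH(M)\le(M+N)H(M-1).
\]
So the integer $H(M)-H(M-1)$ is at most $Nm/(M+N)=m/q$.
\end{proof}

Inequality \eqref{eq:decay} in the next proof is the simplest case of the decay of singular values for matrices of small displacement rank; see Beckermann and Townsend \cite{BT}.

\begin{lemma}\label{lem:matrix}
Let $U_1,U_2$ be invertible complex $m\times m$ matrices whose rows are unit vectors, and let $Y=U_2U_1^{-1}$. Let $\Delta_1,\Delta_2$ be diagonal matrices such that $Y\Delta_1-\Delta_2Y$ has rank at most $\nu$. Let $0<r<1$. Suppose that all diagonal entries of $\Delta_2$ have modulus at least $1$, and that $t$ diagonal entries of $\Delta_1$ have modulus at most $r$. Then
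\[
 \nu\Bigl\lfloor\frac{t}{2\nu}\Bigr\rfloor^2\log\frac1r\le2m-\log\abs{\det U_1}-\log\abs{\det U_2}.
\]
\end{lemma}
\begin{proof}
Put $p=\lfloor t/(2\nu)\rfloor$ and $j=p\nu$, so that $2j\le t$. The right hand side is positive, so we may assume that $p\ge1$.

Let $Y'$ be the $m\times t$ matrix formed by the columns of $Y$ that correspond to the $t$ small entries, and let $\Delta_1'$ be the corresponding block of $\Delta_1$. Write $s_1\ge\cdots\ge s_t>0$ for the singular values of $Y'$. The matrices $Y'$ and $\Delta_2^{-1}Y'\Delta_1'$ differ by a matrix of rank at most $\nu$, and the $i$-th singular value of the second is at most $rs_i$. By the minimax principle,
\begin{equation}\label{eq:decay}
 s_{i+\nu}\le r\,s_i\qquad(1\le i\le t-\nu).
\end{equation}
Hence $s_{i+j}\le r^ps_i$ for $1\le i\le j$, and
\begin{equation}\label{eq:ratio}
 \frac{s_1\cdots s_j}{s_{j+1}\cdots s_{2j}}\ge r^{-pj}=r^{-\nu p^2}.
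\end{equation}

The product of any $j$ of the $s_i$ is the length of the image under $\wedge^jY$ of a unit vector, namely the exterior product of the corresponding right singular vectors of $Y'$. So the left hand side of \eqref{eq:ratio} is at most $\norm{\wedge^jY}\,\norm{\wedge^jY^{-1}}$, in operator norms.

Let $U$ be $U_1$ or $U_2$. For $0\le i\le m$ the matrix $\wedge^iU$ has at most $2^m$ rows, each of length at most $1$, so $\norm{\wedge^iU}\le2^{m/2}$. Moreover $\norm{\wedge^jU^{-1}}=\norm{\wedge^{m-j}U}/\abs{\det U}$, as one sees from the singular values of $U$. Therefore
\[
 \norm{\wedge^jY}\,\norm{\wedge^jY^{-1}}\le\frac{4^m}{\abs{\det U_1}\,\abs{\det U_2}},
\]
and the result follows on taking logarithms.
\end{proof}

\begin{prop}\label{prop:upper}
Let $\Sigma_1,\Sigma_2$ be frames, and let $0<r<1$. Let $\psi=\ell_1/\ell_0$, where $\ell_0\in S_1$ has no zero on $\Sigma_1\cup\Sigma_2$ and $\ell_1$ is a complex linear form. Suppose that $\abs{\psi}\ge1$ on $\Sigma_2$, and that $\abs{\psi}\le r$ at $t$ points of $\Sigma_1$. Then
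\[
 \nu\Bigl\lfloor\frac{t}{2\nu}\Bigr\rfloor^2\log\frac1r\le2m-\log\vol(\Sigma_1)-\log\vol(\Sigma_2).
\]
\end{prop}
\begin{proof}
Scale each $x_P\in\CC^{N+1}$ so that $\norm{\Phi(x_P)}=1$. For $i=1,2$, the map $\ev_i\colon V\to\CC^m$ given by $g\mapsto(g(x_P))_{P\in\Sigma_i}$ is an isomorphism.

By Proposition~\ref{prop:phi}, the rule $\lambda\mapsto\lambda\circ\Phi$ maps the complex linear forms on the target of $\Phi$ onto $V$. Let $E$ be the subspace of the target on which the kernel of this map vanishes. Then $V$ is the dual of $E$, and $E$ contains $\Phi(x_P)$ for every point $P$ of $W$. Fix an orthonormal basis of $E$, and let the rows of $U_i$ be the coordinate vectors of the $\Phi(x_P)$ for $P\in\Sigma_i$. These rows are unit vectors, and $\abs{\det U_i}=\vol(\Sigma_i)$. Moreover $U_i$ is the matrix of $\ev_i$ in the dual basis of $V$. Thus $Y=U_2U_1^{-1}$ satisfies $\ev_2=Y\ev_1$.

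Let $\Delta_i$ be the diagonal matrix with entries $\psi(P)$ for $P\in\Sigma_i$. For every complex form $g$ of degree $M-1$,
\[
 Y\Delta_1\ev_1(\ell_0g)=Y\ev_1(\ell_1g)=\ev_2(\ell_1g)=\Delta_2Y\ev_1(\ell_0g).
\]
The form $\ell_0$ is non-zero in the domain $S/I$. Multiplication by it is therefore injective, and remains so over $\CC$. So the vectors $\ev_1(\ell_0g)$ fill a space of dimension $H(M-1)$. By Lemma~\ref{lem:hilb} the rank of $Y\Delta_1-\Delta_2Y$ is at most $\nu$, and Lemma~\ref{lem:matrix} applies.
\end{proof}

\section{Step 5: Counting the Points}\label{sec:5}

We now prove Theorem~\ref{thm:count}. Write $Z=Z(D,B)$, and note that $A\ge100D^2$. Let $q=d^L$ be the least power of $d$ with $q\ge2A\log_2A$. The function $x/\log_2x$ is increasing for $x\ge3$, and its value at $2A\log_2A$ is at least $A$. Since $L\le\log_2q$, we have
\begin{equation}\label{eq:q}
 AL\le q<3dA\log A .
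\end{equation}
In particular $q\ge4D$ and $M\ge D$. Define $r$ and $\delta$ by
\[
 \log\frac1r=1+32NnD^2B,\qquad\delta=\frac{r^2}{50}.
\]
Since $M<Nq$ and $150e^2<1200$, it is enough to prove that
\begin{equation}\label{eq:claim}
 \#\bigl(Z\cap W(\Kb)\bigr)\le\deg(W)\,(M/\delta)^k
\end{equation}
for every integral $W$ of dimension $k$. As is usual in the determinant method (see \cite{BP}), we cut by hypersurfaces and use B\'ezout's theorem.

If $k=0$, then $W(\Kb)$ has $\deg(W)$ elements and \eqref{eq:claim} holds. Let $k\ge1$, and assume \eqref{eq:claim} in dimension $k-1$. Put $T=Z\cap W(\Kb)$, and suppose for a contradiction that $\#T>\deg(W)(M/\delta)^k$. Let $K'/K$ be a finite Galois extension over which all points of $T$ are defined, and let $G$ be its group.

\begin{lemma}\label{lem:frame}
Every $G$-stable subset $T'\subset T$ with $\#T'\ge\delta\,\#T$ contains a frame.
\end{lemma}
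\begin{proof}
Let $g\in S_M\setminus I$. By B\'ezout's theorem, the zero set of $g$ on $W$ is a union of integral subschemes of dimension $k-1$ whose degrees sum to at most $M\deg(W)$. By induction it contains at most
\[
 M\deg(W)(M/\delta)^{k-1}<\delta\,\#T
\]
points of $T$. So $g$ does not vanish on $T'$. The kernel of the evaluation map $V\to\CC^{T'}$ is defined over $K$, because $T'$ is $G$-stable. Hence this kernel is zero, and some $m$ of the evaluations are independent.
\end{proof}

Since $T$ is finite and $K$ is infinite, there are $\ell_0,\ell\in S_1$ such that $\ell_0$ has no zero on $T$ and $\varphi=\ell/\ell_0$ is injective on $T$. We have $\delta\,\#T>M\ge D$. So Lemma~\ref{lem:sep} provides $G$-stable sets $T_1,T_2$ and a function $\psi=\ell_1/\ell_0$, where $\ell_1$ is a complex linear form. By Lemma~\ref{lem:frame} we can choose frames $\Sigma_1\subset T_1$ and $\Sigma_2\subset T_2$.

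For $\gamma\in G$, let $t_\gamma$ be the number of points of $\gamma\Sigma_1$ at which $\abs{\psi}\le r$, and put $p_\gamma=\lfloor t_\gamma/(2\nu)\rfloor$. Since $\gamma\Sigma_2\subset T_2$, Proposition~\ref{prop:upper} gives
\begin{equation}\label{eq:gamma}
 \nu p_\gamma^2\log\frac1r\le2m-\log\vol(\gamma\Sigma_1)-\log\vol(\gamma\Sigma_2).
\end{equation}

We average this over $G$. The orbit of a point of $\Sigma_1$ has at most $D$ elements, and $\abs{\psi}\le r$ at one of them at least. So the mean of $t_\gamma$ is at least $m/D$. As $m/\nu\ge q\ge4D$, the mean of $p_\gamma$ is at least
\[
 \frac{m}{2\nu D}-1\ge\frac{m}{4\nu D}.
\]
By convexity, the mean of $\nu p_\gamma^2$ is at least $m^2/(16\nu D^2)\ge mq/(16D^2)$. The mean of the right hand side of \eqref{eq:gamma} is bounded by Proposition~\ref{prop:lower}. We obtain
\[
 q\log\frac1r\le32D^2\,(1+nNqB+nNdLc).
\]
By the choice of $r$, the terms involving $B$ cancel. Since $nNdLc\ge2$, what remains is
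\[
 q\le32D^2(1+nNdLc)\le48\,Nd\,nD^2c\,L<AL .
\]
This contradicts \eqref{eq:q}, and Theorem~\ref{thm:count} is proved. \qed

\section{Deciding Preperiodicity}\label{sec:alg}

We turn to Theorem~\ref{thm:alg}. Let $s$ be the length of the input. Implied constants in this section are effective and depend only on $N$. The quantities $n$, $d$, $h(f)$, $h(P)$ and $h(Q)$ are at most $s^{O(1)}$, and by Lemma~\ref{lem:c} we may take $c\le s^{O(1)}$. Theorem~\ref{thm:count}, with $W=\PP^N$, then gives a computable integer $J\le s^{O(1)}$ such that
\begin{equation}\label{eq:J}
 \#Z(1,1/n)\le J .
\end{equation}

The \emph{normal form} of a point of $\PP^N(K)$ is obtained by scaling its first non-zero coordinate to $1$, and writing each coordinate in the basis $1,\theta,\ldots,\theta^{n-1}$ with reduced rational coefficients.

\begin{lemma}\label{lem:size}
The normal form of a point of height at most $\eta$ has length at most $(s+\eta)^{O(1)}$.
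\end{lemma}
\begin{proof}
Each coordinate $\alpha$ has Weil height at most $\eta$. So its conjugates, and the leading coefficient $b$ of its minimal polynomial over $\ZZ$, have modulus at most $e^{n\eta}$. Since $b\alpha$ is integral, $\operatorname{disc}(\theta)\,b\alpha$ lies in $\ZZ[\theta]$. This bounds the denominators of the coefficients of $\alpha$. The coefficients solve a Vandermonde system in the conjugates of $\theta$, whose determinant has modulus $\abs{\operatorname{disc}(\theta)}^{1/2}\ge1$. Cramer's rule then bounds their absolute values.
\end{proof}

Choose an integer $\eta\le s^{O(1)}$ with $\eta\ge h(Q)+2c$. Let $\Lambda$ be the bound that Lemma~\ref{lem:size} gives for this $\eta$, and put $j_0=\lceil\log_2(n\eta)\rceil$. The algorithm is as follows:
\begin{enumerate}
\item Compute in turn the normal forms of $P_i=f^i(P)$ for $0\le i\le J+j_0$, stopping early if one of them has length greater than $\Lambda$.
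\item Declare $P$ preperiodic if and only if two of the computed points are equal. In that case the computed points make up its orbit.
\item Declare that $Q$ is in the orbit if and only if it is one of the computed points. In that case return the least index.
\end{enumerate}
Each iteration evaluates $F$ at a point of length at most $\Lambda$ and performs one inversion in $K$. So the total running time is $s^{O(1)}$.

Positive answers are clearly correct. Suppose that $P$ is preperiodic. Then every $P_i$ has height at most $c$, so there is no early stop. By \eqref{eq:J}, two of $P_0,\ldots,P_J$ coincide.

Now suppose that $Q=P_i$, with $i$ least. The points $P_0,\ldots,P_i$ are then distinct, and $\hh(P_j)=d^{j-i}\hh(Q)$. For $j\le i$ this gives $h(P_j)\le h(Q)+2c\le\eta$, so none of these points causes an early stop. For $j\le i-j_0$ it gives $\hh(P_j)\le2^{-j_0}\eta\le1/n$. By \eqref{eq:J} we have $i<J+j_0$, so $Q$ is found. This proves Theorem~\ref{thm:alg}. \qed

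\section{Examples}\label{sec:examples}

First we test the shape of Theorem~\ref{thm:count} on the map $f=(x_0^2:\cdots:x_N^2)$. Here $\hh=h_\infty$, and $c$ depends only on $N$.
\begin{itemize}
\item Over the field of $p$-th roots of unity, with $p$ prime, we have $n=p-1$ and there are at least $p^N$ preperiodic points. So the exponent of $n$ in \eqref{eq:intro} cannot be lowered.
\item For $N=1$ and $K=\QQ$, the roots of unity of order at most $D$ give $(3/\pi^2+o(1))D^2$ points of $Z(D,0)$. Our bound is $O(D^2\log D)$. We do not claim that the exponent of $D$ is optimal in higher dimension.
\end{itemize}

Next, consider a general polarised dynamical system. This consists of a geometrically integral projective variety $X$ over a number field $K_0$, an endomorphism $f$ of $X$, and an ample line bundle $\mathcal L$ with $f^*\mathcal L\cong\mathcal L^{\otimes d}$ and $d\ge2$. Write $\hh_{\mathcal L}$ for its canonical height.

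\begin{cor}\label{cor:pol}
There is a constant $C=C(X,f,\mathcal L)$ with the following property. For every number field $K\supset K_0$ of degree $n$ and every $D\ge1$, at most
\[
 C\,\bigl(nD^2\log(2nD)\bigr)^{\dim X}
\]
points $P\in X(\Kb)$ satisfy $[K(P):K]\le D$ and $\hh_{\mathcal L}(P)\le1/(nD^2)$.
\end{cor}
\begin{proof}
By Fakhruddin \cite[\S2]{Fa}, some power $\mathcal L^{\otimes b}$ embeds $X$ in a projective space over $K_0$ in such a way that $f$ extends to an endomorphism of that space given by forms of degree $d$. The canonical height of the extension restricts to $b\,\hh_{\mathcal L}$, and its constant $c$ can be taken independent of $K$. Apply Theorem~\ref{thm:count} with $W=X_K$ and $B=b/(nD^2)$.
\end{proof}

For $D=1$, the case $X=\PP^1$ is Baker's estimate, and the case of multiplication by $2$ on an abelian variety is Masser's.

Finally, we consider fields of definition of periodic points. For surfaces, an exponential lower bound in part (2) below is due to Yap \cite{Y1}.

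\begin{cor}
Fix an endomorphism $f$ of $\PP^N$ over $K$, of degree $d\ge2$, and let $\Pi_j$ be the set of solutions of $f^j(P)=P$ in $\PP^N(\Kb)$. As $j\to\infty$:
\begin{enumerate}
\item all but a proportion $O(j^{-N})$ of the points of $\Pi_j$ have degree greater than $d^{j/2}/j$ over $K$;
\item $[K(\Pi_j):K]\gg d^j/j$.
\end{enumerate}
\end{cor}
\begin{proof}
Briend and Duval \cite{BD} proved that $d^{-Nj}$ times the counting measure on the repelling points of $\Pi_j$ converges to a probability measure. Hence $\#\Pi_j\ge(1-o(1))d^{Nj}$.

By Theorem~\ref{thm:count}, only $O((D^2\log 2D)^N)$ preperiodic points have degree at most $D$. For $D=\lfloor d^{j/2}/j\rfloor$ this is $O(d^{Nj}j^{-N})$, which proves (1).

Let $n_j$ be the degree of $K(\Pi_j)$ over $\QQ$. Applying \eqref{eq:intro} over that field gives $n_j\log 2n_j\gg d^j$, which proves (2).
\end{proof}

For the $d$-th power map over $\QQ$, the field in (2) is generated by a root of unity of order $d^j-1$. So (2) is sharp up to the factor $j$.

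\begin{thebibliography}{FRL06}

\bibitem[Bak06]{Ba} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[BT17]{BT} B.~Beckermann and A.~Townsend, \emph{On the singular values of matrices with displacement structure}, SIAM J. Matrix Anal. Appl. \textbf{38} (2017), 1227--1248.

\bibitem[Ben07]{Be} R.~L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. \textbf{608} (2007), 123--153.

\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[BD99]{BD} J.-Y. Briend and J.~Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbf{CP}^k$}, Acta Math. \textbf{182} (1999), 143--157.

\bibitem[CS93]{CS} G.~S. Call and J.~H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

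\bibitem[Fak03]{Fa} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[FRL06]{FR} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[GR25]{GR} \'E.~Gaudron and G.~R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).

\bibitem[Hut09]{Hu1} B.~Hutz, \emph{Good reduction of periodic points on projective varieties}, Illinois J. Math. \textbf{53} (2009), 1109--1126.

\bibitem[Hut15]{Hu2} B.~Hutz, \emph{Determination of all rational preperiodic points for morphisms of $\PP^N$}, Math. Comp. \textbf{84} (2015), 289--308.

\bibitem[KL86]{KL} R.~Kannan and R.~J. Lipton, \emph{Polynomial-time algorithm for the orbit problem}, J. ACM \textbf{33} (1986), 808--821.

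\bibitem[Loo24]{Lo} N.~R. Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, preprint, 2024.

\bibitem[Mas84]{Ma} D.~W. Masser, \emph{Small values of the quadratic part of the N\'eron--Tate height on an abelian variety}, Compositio Math. \textbf{53} (1984), 153--170; sharpened in a letter to D.~Bertrand, 1986.

\bibitem[MS94]{MS} P.~Morton and J.~H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), no.~2, 97--110.

\bibitem[Nor50]{No} D.~G. Northcott, \emph{Periodic points on an algebraic variety}, Ann. of Math. \textbf{51} (1950), 167--177.

\bibitem[Yap24]{Y1} J.~W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, preprint, 2024.

\bibitem[Yap25]{Y2} J.~W. Yap, \emph{On the number of small points for rational maps}, preprint, 2025.

\end{thebibliography}

\end{document}
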